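\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\p}{\mathbb P}
\newcommand{\rat}{\dashrightarrow}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\covgon}{cov.gon}
\DeclareMathOperator{\covgen}{cov.gen}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}

\title[Genus and gonality of birational self-maps]{Genus and gonality of birational self-maps in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A hypersurface contracted by a birational self-map of a smooth projective variety $X$ of dimension $n\ge 3$ is birational to a product $\p^1\times S$. We prove that the covering gonality of $S$ is unbounded exactly when $X$ is birational to a conic bundle, which answers a question of Blanc, Cheltsov, Duncan and Prokhorov. The covering genus of $S$ is unbounded exactly when $X$ is birational to a conic bundle or to a del Pezzo fibration of degree $d\ge3$ with a multisection of degree less than $d$. We also classify the fourfolds whose contracted hypersurfaces have unbounded degree of irrationality.
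\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n\ge3$. An irreducible hypersurface $E\subset X$ is \emph{contracted} by $\varphi\in\Bir(X)$ if its image has codimension at least $2$. By a theorem of Abhyankar, $E$ is then birational to $\p^1\times S$ for a variety $S$ of dimension $n-2$. We ask how complicated $S$ can be as $\varphi$ runs through $\Bir(X)$.

The \emph{covering gonality} $\covgon(S)$ and the \emph{covering genus} $\covgen(S)$ are the least gonality and the least geometric genus of the general member of a family of curves covering $S$. They depend only on $E$. Indeed, if the maximal rationally connected (MRC) quotient of $E$ has dimension $n-2$, it is birational to $S$; otherwise $S$ is uniruled and the two numbers are $1$ and $0$. We say that the covering gonality (or genus) of $\Bir(X)$ is \emph{bounded} if $\covgon(S)$ (or $\covgen(S)$) is bounded over all contracted hypersurfaces.

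For threefolds, Blanc, Cheltsov, Duncan and Prokhorov \cite[Theorem~1.1]{BCDP} showed that unbounded gonality characterises conic bundles, and that unbounded genus characterises conic bundles and cubic surface fibrations, up to birational equivalence. For $n\ge4$ they treated the covering gonality of trivial conic bundles and of solid Fano varieties, and asked two questions. The first one \cite[Question~1.2]{BCDP} concerns non-trivial conic bundles; its answer can be read off from \cite[Proposition~6.9]{BLZ}, see \cite[\S3]{Flo}. The second one \cite[Question~1.3]{BCDP} asks whether the covering gonality is bounded for every variety that is not birational to a conic bundle. We answer it, and extend the whole classification to all dimensions.

By a \emph{conic bundle}, or a \emph{del Pezzo fibration of degree $d$}, we mean a morphism $Y\to B$ whose generic fibre is a smooth conic, or a smooth del Pezzo surface of degree $d$, over $\C(B)$. There is no condition on the Picard rank. A \emph{multisection of degree $r$} is the closure of a closed point of degree $r$ of the generic fibre.

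\begin{theorem}\label{Main}
Let $X$ be a smooth complex projective variety of dimension $n\ge3$.
\begin{enumerate}
\item\label{M1} If $X$ is birational to a conic bundle, then $\Bir(X)$ has unbounded covering gonality and unbounded covering genus.
\item\label{M2} If $X$ is birational to a del Pezzo fibration of degree $d\ge3$ with a multisection of degree less than $d$, then $\Bir(X)$ has unbounded covering genus.
\item\label{M3} If $X$ is not as in \eqref{M1}, then $\Bir(X)$ has bounded covering gonality.
\item\label{M4} If $X$ is neither as in \eqref{M1} nor as in \eqref{M2}, then $\Bir(X)$ has bounded covering genus.
\end{enumerate}
\end{theorem}

Over a curve, every del Pezzo fibration has a section, and those of degree at least $4$ are birational to conic bundles \cite[Lemma~2.5]{BCDP}. So the case $n=3$ is the theorem quoted above. For each $n\ge4$, the threefold criterion for the genus fails in both directions (Examples~\ref{ExCubic} and~\ref{ExQuartic}).

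Parts \eqref{M3} and \eqref{M4} hold in the following uniform form.

\begin{theorem}\label{Uniform}
For each $n\ge3$ there is an integer $c_n$ with the following property. Let $X$ be a smooth complex projective variety of dimension $n$, not birational to a conic bundle, and let $R$ be its MRC quotient. For all but finitely many birational classes $\p^1\times S$ of hypersurfaces contracted by elements of $\Bir(X)$:
\begin{enumerate}
\item $\covgon(S)\le c_n$ if $\dim R\ne n-2$, and $\covgon(S)\le\max\{c_n,8\covgon(R)\}$ if $\dim R=n-2$;
\item $\covgen(S)\le c_n$, unless $X$ is as in Theorem~\textup{\ref{Main}\eqref{M2}}.
\end{enumerate}
\end{theorem}

The covering invariants say nothing when $S$ is uniruled. A finer generalisation of the gonality is the \emph{degree of irrationality} $\irr(E)$, the least degree of a dominant rational map $E\rat\p^{n-1}$. We settle this version of the problem for fourfolds.

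\begin{theorem}\label{Four}
Let $X$ be a smooth complex projective fourfold. The hypersurfaces contracted by elements of $\Bir(X)$ have unbounded degree of irrationality if and only if $X$ is birational to one of the following:
\begin{enumerate}
\item a conic bundle;
\item a del Pezzo fibration of degree at least $5$;
\item a del Pezzo fibration of degree $4$ with a multisection of degree at most~$3$.
\end{enumerate}
\end{theorem}

For $n\ge5$ we prove only the ``if'' part of this statement.

Several earlier works are close to ours. Birkar's boundedness theorem is used to bound Sarkisov links in \cite[\S4]{BCDP} and \cite[\S5]{BLZ}. Links of large covering genus between fibrations in Severi--Brauer surfaces appear in \cite{BSY}, and links between sextic del Pezzo surfaces are studied in \cite{KY}. Unboundedness of the motivic invariants of self-maps is proved in \cite{LS}. Special fibres of Fano fibrations, the subject of \cite[Question~4.6]{BCDP}, are studied in \cite{BL,Bir23,BQ}; we do not use these three papers.

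The proofs go as follows. For the bounds, we fix a contracted hypersurface $E$ and follow it along a chain of Sarkisov links, until it first fails to be a divisor dominating the base. At that moment $E$ is visible on the generic fibre of the link, which is a terminal Fano variety, and so $E$ is fibred in varieties of bounded degree (Section~\ref{SecBound}). This develops an idea from the proof of \cite[Lemma~4.5]{BCDP}, where fibres of del Pezzo fibrations are traced back to a link over a point. For Theorem~\ref{Main}\eqref{M2}, we move a closed point in a pencil on an anticanonical curve and complete its blow-up to a self-map (Section~\ref{SecDP}). For cubic surfaces these self-maps are the Bertini involutions used in \cite[\S5]{BCDP}. Theorem~\ref{Four} requires in addition a bound on discriminant curves and a study of degenerations of involutions (Section~\ref{SecFour}).

\section{The case of conic bundles and of torus actions}

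Varieties are irreducible, projective and complex unless stated otherwise, and hypersurfaces are irreducible. For a normal variety $X$, let $\Exc(X)$ be the set of birational classes of the hypersurfaces contracted by elements of $\Bir(X)$. The next lemma allows us to change the model freely.

\begin{lemma}\label{Invariance}
If $X$ and $X'$ are normal and birational, then $\Exc(X)$ and $\Exc(X')$ differ by finitely many classes.
\end{lemma}
\begin{proof}
Identify the two function fields, and view hypersurfaces as valuations. Only finitely many valuations are hypersurfaces on exactly one of $X$ and $X'$. Let $E\subset X$ be contracted by $\varphi$, so that the valuation $\varphi_*E$ is not a hypersurface of $X$. The residue fields of $E$ and $\varphi_*E$ are isomorphic. Unless this field is the residue field of one of the finitely many valuations above, $E$ is a hypersurface of $X'$ and $\varphi_*E$ is not.
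\end{proof}

As mentioned, Theorem~\ref{Main}\eqref{M1} is known from \cite{BLZ}. We give a short proof, whose two lemmas are needed again in Section~\ref{SecFour}.

\begin{definition}
Let $F$ be a smooth, projective, geometrically irreducible variety over a field $K$ of characteristic $0$. A \emph{degenerating family} on $F$ is a birational self-map of $F\times\p^1_K$ over $\p^1_K$ which contracts the fibre over some closed point of $\p^1_K$.
\end{definition}

We will use that a connected linear algebraic group over $K$ has a maximal torus defined over $K$, is unirational, and has a dense set of $K$-points \cite[18.2, 18.3]{Bor}.

\begin{lemma}\label{Torus}
If a non-trivial $K$-torus $G$ acts faithfully on $F$, then $F$ has a degenerating family.
\end{lemma}
\begin{proof}
Take a non-constant rational map $\gamma\colon\p^1_K\rat G$. As $G$ is affine, $\gamma$ is undefined at some closed point $t_0$. Over $\bar K$, with a local parameter $s$ at a point above $t_0$, write $\gamma=\lambda(s)\gamma_0$, where $\gamma_0$ is regular and $\lambda$ is a non-trivial cocharacter. Embed $F_{\bar K}$ equivariantly in a projective space on which $G$ acts diagonally. Then for each $x\in F(\bar K)$ the limit of $\gamma\cdot x$ at $s=0$ is fixed by $\lambda$. Hence $(x,t)\mapsto(\gamma(t)x,t)$ contracts the fibre over $t_0$.
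\end{proof}

\begin{lemma}\label{Specialise}
Let $\pi\colon X\to B$ be a surjective morphism of smooth varieties with $\dim B\ge2$, whose generic fibre has a degenerating family. Then there are hypersurfaces $\Gamma\subset B$ of arbitrarily large covering gonality such that the general fibre of $\pi$ over $\Gamma$ is smooth and irreducible, and the hypersurface of $X$ swept out by these fibres is contracted by an element of $\Bir(X/B)$.
\end{lemma}
\begin{proof}
The family gives a birational self-map $\Phi$ of $X\times\p^1$ over $B\times\p^1$. We may assume that it degenerates at a closed point $t_0\neq\infty$. The closure $D\subset B\times\p^1$ of $t_0$ is generically finite over $B$. For general $(b,t)\in D$, the map $\Phi$ is defined at a general point of $X_b\times\{t\}$ and is not dominant on this fibre.

Let $A$ be very ample on a resolution $\tilde D$ of $D$, choose $k_0$ such that $K_{\tilde D}+k_0A$ is base-point free, and let $\tilde\Gamma\in|kA|$ be general, with $k>k_0$. By adjunction, $K_{\tilde\Gamma}-(k-k_0)A|_{\tilde\Gamma}$ is effective. So $K_{\tilde\Gamma}$ is birationally $(k-k_0)$-very ample, which implies $\covgon(\tilde\Gamma)\ge k-k_0+2$ by \cite[Theorem~1.10]{BDELU}. As $|kA|$ separates the points of a general fibre of $\tilde D\to B$, the variety $\tilde\Gamma$ maps birationally onto a hypersurface $\Gamma\subset B$.

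The coordinate $t$ of $\p^1$ thus defines a rational function on $\Gamma$. Lift it to $\tau\in\mathcal O_{B,\Gamma}$. After adding to $\tau$ a general scalar multiple of a local equation of $\Gamma$, the graph of $\tau$ passes through a general point of $B\times\p^1$. The restriction of $\Phi$ over this graph is then an element of $\Bir(X/B)$. It contracts the general fibre over $\Gamma$, because $\tilde\Gamma$ passes through a general point of $\tilde D$.
\end{proof}

\begin{proposition}\label{Conic}
If $X\to B$ is a conic bundle with $X$ smooth of dimension at least $3$, then the covering gonality and the covering genus of $\Bir(X)$ are unbounded.
\end{proposition}
\begin{proof}
We may assume that $B$ is smooth. The automorphism group of a conic contains a non-trivial torus, so the two lemmas apply. The contracted hypersurfaces that they give are conic bundles over varieties $\Gamma$ of large covering gonality. Such a $\Gamma$ is not uniruled, so it is the MRC quotient of the hypersurface, and $S$ is birational to $\Gamma$. Finally, $\covgen(S)\ge\covgon(S)-1$.
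\end{proof}

\section{Reminders on Sarkisov links and Fano varieties}

A \emph{Mori fibre space} $X/B$ is a surjective morphism with connected fibres onto a normal variety of smaller dimension, such that $X$ is terminal and $\Q$-factorial, $\rho(X/B)=1$ and $-K_X$ is relatively ample. Its generic fibre has Picard rank $1$ and its base has rational singularities. A \emph{birational contraction} is a birational map whose inverse contracts no divisor.

We need the Sarkisov program \cite{HM} in the following form; see \cite[\S3 and Theorem~4.28]{BLZ} and \cite[Theorem~3.4, Remark~3.5]{BCDP}.

\begin{theorem}\label{Sarkisov}
Up to isomorphisms of Mori fibre spaces, any birational map between Mori fibre spaces is a product of Sarkisov links. For a link $\chi\colon X_1/B_1\rat X_2/B_2$, there are surjective morphisms $B_i\to Z$ with connected fibres onto a normal variety, a terminal variety $T\to Z$ with $-K_T$ ample over $Z$, and birational contractions $T\rat X_i$ over $Z$ which induce $\chi$. If $\chi$ contracts a divisor, then $B_2=Z$.
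\end{theorem}

We call $Z$ the \emph{base} and $T$ the \emph{central model} of the link. The last assertion holds because only links of types II and III contract a divisor. The general fibres of $T\to Z$ and of $X_i\to B_i$ are terminal Fano varieties, hence rationally connected \cite{Zha}.

\begin{theorem}[{\cite[Theorem~1.1, Corollary~1.2]{Bir21}}]\label{BAB}
Fix $n$ and $\epsilon>0$. The varieties $V$ of dimension at most $n$ that carry a big boundary $\Delta$ with $(V,\Delta)$ $\epsilon$-lc and $K_V+\Delta\sim_\Q0$ form a bounded family. In particular, there are integers $N,\delta\ge2$, depending only on $n$, such that for each terminal Fano variety $V$ of dimension at most $n$, the divisor $-NK_V$ is Cartier and very ample, and $(-NK_V)^{\dim V}\le\delta$.
\end{theorem}

We fix $N$ and $\delta$ from now on. They also work for geometric generic fibres, since the algebraic closure of a complex function field is isomorphic to $\C$.

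Let $F$ be a del Pezzo surface of degree $d$ over a field $K$ of characteristic $0$. A reduced finite subscheme of $F$ is \emph{in general position} if its blow-up is a del Pezzo surface. If its degree is $d-2$ or $d-1$, it defines a Geiser or a Bertini involution in $\Bir(F)$. The classification of two-dimensional links gives the following.

\begin{theorem}[{\cite[Theorems~2.5 and~2.6]{Isk}}]\label{Isk}
Assume that $F$ has Picard rank $1$, and that either $d\le3$, or $d=4$ and $F(K)=\varnothing$. Then $F$ is not birational to a conic bundle. Every birational map from $F$ to a del Pezzo surface of Picard rank $1$ is a product of Geiser and Bertini involutions of $F$ centred at closed points, followed by an isomorphism.
\end{theorem}

\section{Bounding the covering gonality and the covering genus}\label{SecBound}

\begin{definition}
A variety $E$ \emph{has degree at most $\delta$ over} a variety $\Gamma$ if there is a dominant rational map $E\rat\Gamma$ whose generic fibre is birational over $\C(\Gamma)$ to an integral closed subscheme of degree at most $\delta$ of a projective space over $\C(\Gamma)$.
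\end{definition}

\begin{lemma}\label{Degree}
Assume that $E$ has degree at most $\delta$ over $\Gamma$, and put $e=\dim E-\dim\Gamma$.
\begin{enumerate}
\item\label{D1} We have $\irr(E)\le\delta\irr(\Gamma)$, where $\irr(\mathrm{point})=1$.
\item\label{D2} If $e\ge2$ and $E$ is birational to $\p^1\times S$, then $\covgon(S)\le\delta$ and $\covgen(S)\le\delta^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
A general linear projection gives a dominant map $E\rat\p^e\times\Gamma$ of degree at most $\delta$. This proves \eqref{D1}.

For \eqref{D2}, we may assume that $E\subset\p^M\times\Gamma$ and that its general fibre has degree at most $\delta$. At a general point $x\in E$, the fibre is smooth of dimension $e\ge2$, while the kernel of the differential of $E\rat S$ is a line. A general linear subspace of codimension $e-1$ through $x$ therefore cuts the fibre in a curve whose component through $x$ is not contracted by $E\rat S$. This component has degree at most $\delta$, hence gonality at most $\delta$ and genus at most $\delta^2$. The same bounds hold for its image in $S$.
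\end{proof}

In the next two lemmas, $\chi\colon X_1/B_1\rat X_2/B_2$ is a link in dimension $n$ with base $Z$ and central model $T$, and $E\subset X_1$ is a hypersurface that \emph{dominates $Z$}. Note that $E$ is also a divisor on $T$.

\begin{lemma}\label{Contracted}
If $\chi$ contracts $E$, then $E$ has degree at most $\delta$ over $Z=B_2$. If moreover $\dim Z=n-2$, then $X_2/Z$ is a del Pezzo fibration of some degree $d$, and $E$ is birational to $\p^1\times S$ for a multisection $S$ of degree less than $d$.
\end{lemma}
\begin{proof}
The geometric generic fibres $V$ of $T/Z$ and $V'$ of $X_2/Z$ are terminal Fano varieties of the same dimension $m$. Let $p\colon W\to V$ and $q\colon W\to V'$ be a common resolution. With compatible canonical divisors, put
\[
H=-Np^*K_V,\qquad H'=-Nq^*K_{V'},\qquad G=H'-H .
\]
The divisors $H$ and $H'$ are nef and integral. The divisor $G$ is $q$-exceptional, because $V\rat V'$ is a birational contraction, and $-G$ is $q$-nef. By the negativity lemma \cite[Lemma~3.39]{KM}, $G\ge0$.

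Let $\tilde E\subset W$ be the strict transform of the geometric generic fibre of $E$, a reduced divisor. The coefficient in $G$ of a component of $\tilde E$ is $N$ times its discrepancy over $V'$, which is positive as $V'$ is terminal. So $G\ge\tilde E$. Since $H,H'$ are nef and $H'-H$ is effective, we get
\[
H^{m-1}\cdot\tilde E\le H^{m-1}\cdot G\le H^{m-1}\cdot H'\le H^{m-2}\cdot H'^2\le\dots\le H'^m\le\delta .
\]
Thus the generic fibre of $E$ has degree at most $\delta$ in the embedding given by $-NK_T$.

If $m=2$, then $V$ and $V'$ are smooth del Pezzo surfaces. The birational contraction $V\rat V'$ is then the blow-up of $d-K_V^2<d$ distinct points. So the generic fibre of $E$ is the exceptional curve over a closed point of degree less than $d$, which is a projective line over the residue field.
\end{proof}

\begin{lemma}\label{Vertical}
If $\chi(E)$ is a hypersurface that does not dominate $B_2$, then its image $\Gamma\subset B_2$ is a hypersurface, and $E$ has degree at most $\delta$ over $\Gamma$.
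\end{lemma}
\begin{proof}
We view $E$ on $X_2$. It is disjoint from a general fibre and $\rho(X_2/B_2)=1$, so by the cone theorem a multiple of $E$ is the pull-back of a divisor of $B_2$. Hence $\Gamma$ is a hypersurface. Let $\gamma$ be its generic point, and put $e=n-\dim B_2$ and $L=-NK_{X_2}$. As $B_2$ is normal, $X_2\to B_2$ is flat over $\gamma$. As $L$ is relatively ample, Theorem~\ref{BAB} applied to the generic fibre gives
\[
L^e\cdot E_\gamma\le L^e\cdot (X_2)_\gamma\le\delta .
\]

Let $s_0,\dots,s_M$ be a basis of the sections of $-NK_T$ on the generic fibre of $T/Z$. Since $T\rat X_2$ is a birational contraction, these are also sections of the Weil divisor $L$ on the generic fibre of $X_2/Z$, which contains $E_\gamma$. The varieties $T$ and $X_2$ are isomorphic near the generic point of $E$, so the ratios of the $s_i$ generate $\C(E)$ over $\C(Z)$, and a fortiori over $\C(\Gamma)$. They therefore map $E_\gamma$ birationally onto some $E'\subset\p^M_{\C(\Gamma)}$.

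Choose $k$ such that $kL$ is Cartier. The monomials of degree $k$ in the $s_i$ span a linear subsystem of the ample divisor $kL|_{E_\gamma}$, which maps $E_\gamma$ onto the $k$-th Veronese image of $E'$. So $k^e\deg E'\le(kL)^e\cdot E_\gamma\le k^e\delta$.
\end{proof}

For a Mori fibre space $X/B$ of dimension $n$, we fix a dense open set $U\subset B$ over which $-NK_X$ embeds $X$ as a flat family of integral varieties of degree at most $\delta$. Only finitely many hypersurfaces of $X$ lie over $B\setminus U$. Any other hypersurface either dominates $B$, or has degree at most $\delta$ over its image, which is a hypersurface of $B$.

\begin{proposition}\label{Structure}
Let $E\subset X$ be a hypersurface contracted by some $\varphi\in\Bir(X)$ and not lying over $B\setminus U$. Then there is a Mori fibre space $X'/B'$ birational to $X$ such that one of the following holds.
\begin{enumerate}
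\item\label{S1} $E$ has degree at most $\delta$ over a hypersurface of $B'$.
\item\label{S2} $E$ has degree at most $\delta$ over $B'$. If $\dim B'=n-2$, then $X'/B'$ is a del Pezzo fibration of degree $d$ and $E$ is birational to $\p^1\times S$ for a multisection $S$ of degree less than $d$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $E$ does not dominate $B$, then \eqref{S1} holds for $X/B$. Otherwise, decompose $\varphi$ into links
\[
X/B=X_0/B_0\rat X_1/B_1\rat\cdots\rat X_k/B_k=X/B .
\]
Since $\varphi$ contracts $E$, there is a first index $i\ge1$ such that the image of $E$ in $X_i$ is not a hypersurface dominating $B_i$. Then $E$ is a hypersurface of $X_{i-1}$ that dominates $B_{i-1}$, and hence the base of the link $X_{i-1}\rat X_i$. Lemma~\ref{Contracted} or Lemma~\ref{Vertical} gives the result, with $X'/B'=X_i/B_i$.
\end{proof}

\begin{lemma}\label{Psef}
A smooth variety $X$ with $\Exc(X)$ infinite is birational to a Mori fibre space.
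\end{lemma}
\begin{proof}
If $K_X$ is not pseudo-effective, this is \cite[Corollary~1.3.3]{BCHM}. Assume that $K_X$ is pseudo-effective, and let $N_\sigma$ denote the negative part of the divisorial Zariski decomposition. For a birational morphism $p\colon W\to X$ with $W$ smooth, we have $N_\sigma(K_W)=N_\sigma(p^*K_X)+K_{W/X}$ and $p_*N_\sigma(K_W)=N_\sigma(K_X)$ \cite[Chapter~III, \S\S1 and~5]{Nak}. Apply this to the two morphisms $W\to X$ resolving an element of $\Bir(X)$. It shows that each contracted hypersurface is a component of the divisor $N_\sigma(K_X)$, so $\Exc(X)$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{Uniform}}]
Put $c_n=\max\{\delta^2,8\}$. By Lemmas~\ref{Psef} and~\ref{Invariance}, after discarding finitely many classes, we may assume that the hypersurface $E$, birational to $\p^1\times S$, satisfies the conclusion of Proposition~\ref{Structure}. As $X$ is not birational to a conic bundle, $\dim B'\le n-2$. Lemma~\ref{Degree}\eqref{D2} then bounds both invariants of $S$ by $c_n$, except in case \eqref{S2} with $\dim B'=n-2$.

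In that case we may take for $S$ a multisection of degree $r<d\le9$ of $X'/B'$, so $\covgon(S)\le8\covgon(B')$. Either $B'$ is uniruled and $\covgon(B')=1$, or $B'$ is birational to $R$. This proves the first assertion.

If $r\ge2$, then $d\ge3$ and $X$ is as in Theorem~\ref{Main}\eqref{M2}. If $r=1$, then $S$ is birational to $B'$. So either $\covgen(S)=0$, or $E$ lies in the single class of $\p^1\times R$. This proves the second assertion.
\end{proof}

\section{Del Pezzo fibrations of degree at least $3$}\label{SecDP}

In the first two lemmas, $K$ is any field of characteristic $0$. A del Pezzo surface of degree at least $3$ with a rational point is unirational, by theorems of Segre, Manin, Koll\'ar and Pieropan; see \cite[\S\S29--30]{Man}, \cite{Kol} and the introduction of \cite{FvL}. Consequently, if a del Pezzo surface $F$ of degree $d\ge3$ over $K$ has a point over an extension $L$ of degree $r$, then the Weil restriction $\mathrm R_{L/K}F_L$ is unirational over $K$. It is a form of $F^r$, and the $K$-points are dense in all its powers. Hence:
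\begin{itemize}
\item[$(*)$] for each $k$ with $kr<d$, the surface $F$ contains a subscheme of degree $kr$ in general position.
\end{itemize}

\begin{lemma}\label{Pencil}
Let $F_0$ be a del Pezzo surface of degree $d_0\ge3$ over $K$, and assume that the least degree $r_0$ of a closed point of $F_0$ satisfies $r_0<d_0$. Then $r_0$ divides $d_0$. Moreover, $F_0$ is birational to a del Pezzo surface $F$ of degree $d$ with a smooth curve $C\in|-K_F|$ and a morphism $f\colon C\to\p^1_K$ of degree $r$, such that all but finitely many fibres of $f$ over $\p^1(K)$ are in general position, and
\[
(d,r)\in\{(3,2),\ (4,2),\ (6,3),\ (8,4),\ (9,3)\}.
\]
If $d=8$, we may assume that $F_{\bar K}\simeq\p^1\times\p^1$.
\end{lemma}
\begin{proof}
A subscheme in general position lies on a smooth anticanonical curve, namely the image of a general anticanonical curve of its blow-up. By $(*)$, we find a curve of genus $1$ on $F_0$ with divisors of degrees $r_0$ and $d_0$. By Riemann--Roch it has an effective divisor of degree $\gcd(r_0,d_0)$. So $r_0$ divides $d_0$.

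If $r_0=1$ or $r_0=2$, we use $(*)$ to blow up $F_0$ to a del Pezzo surface $F$ of degree $3$ or $4$ respectively, and put $r=2$. This surface still has a point of degree $r_0$. If $r_0\ge3$, we put $F=F_0$ and $r=r_0$; then $(d,r)$ is $(6,3)$, $(8,4)$ or $(9,3)$. A form of the Hirzebruch surface $\mathbb F_1$ has a rational point, so it does not occur here.

In each case, $(*)$ gives a subscheme $\xi\subset F$ of degree $r$ in general position, and $\xi$ lies on a smooth curve $C\in|-K_F|$. Since $r\ge2$, the system $|\xi|$ on $C$ is base-point free, so $\xi$ is a fibre of a morphism $f\colon C\to\p^1_K$. Being in general position is an open condition.
\end{proof}

\begin{lemma}\label{SelfMap}
Let $F$ and $r$ be as in Lemma~\textup{\ref{Pencil}}, and let $x\in F$ be a closed point of degree $r$ in general position. Then some element of $\Bir(F)$ contracts a curve birational to $\p^1_{K(x)}$.
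\end{lemma}
\begin{proof}
Let $\sigma\colon Y\to F$ be the blow-up of $x$. Its exceptional curve is $E\simeq\p^1_{K(x)}$, with geometric components $E_1,\dots,E_r$. It is enough to find a birational morphism $\mu\colon Y\to F'$ which does not contract $E$, and $\alpha\in\Aut(F')$ with $\alpha(\mu(E))\ne\mu(E)$. Indeed, the strict transform of $\alpha^{-1}(\mu(E))$ on $Y$ is then different from $E$. So it is a curve of $F$, and $\sigma\mu^{-1}\alpha\mu\sigma^{-1}$ contracts it onto $x$.

If $d=3$ or $d=4$, take $F'=Y$, and let $\alpha$ be the Bertini or the Geiser involution. Then $\alpha(E_1)+E_1$ is linearly equivalent to $-2K_Y$ or to $-K_Y$. So $\alpha(E_1)\cdot E_1>0$, and $\alpha(E_1)$ is not a component of $E$.

In the other cases, consider on $Y_{\bar K}$ the following classes $E'_1,\dots,E'_r$:
\[
\begin{array}{lll}
d=9: & E_j'=\ell-E+E_j, & \text{where $\ell$ is the class of a line};\\
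d=8: & E_j'=h-E+E_j, & \text{where $h$ has bidegree $(1,1)$};\\
d=6: & E_j'=-K_Y-c_j, & \text{where $c_1,c_2,c_3$ are the conic classes of $F_{\bar K}$}.
\end{array}
\]
They form a Galois-invariant set, and satisfy $E_j'^2=K_Y\cdot E_j'=-1$ and $E_i'\cdot E_j'=0$ for $i\ne j$. So they are disjoint $(-1)$-curves. Their contraction $\mu\colon Y\to F'$ is defined over $K$, and $F'$ is a del Pezzo surface of degree $d$. The curve $E_1$ meets at least two of them, so $\mu(E_1)^2>0$. On a del Pezzo surface of degree $6$, $8$ or $9$, the linear group $G=\Aut^\circ(F')$ acts transitively, over $\bar K$, on the complement of the $(-1)$-curves. Hence the stabiliser of $\mu(E)$ is a proper closed subgroup of $G$. As $G(K)$ is dense, we find $\alpha$ in $G(K)$.
\end{proof}

\begin{lemma}\label{LargeGenus}
Let $K=\C(B)$ with $\dim B\ge1$, let $C$ be a smooth curve of genus $1$ over $K$, and let $f\colon C\to\p^1_K$ be a finite morphism. There are elements $t\in K$ such that $f^{-1}(t)=\operatorname{Spec}\C(S)$ for varieties $S$ of arbitrarily large covering genus.
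\end{lemma}
\begin{proof}
Extend $f$ to a generically finite morphism $W\to B\times\p^1$ with $W$ smooth. Let $A$ and $h$ be the pull-backs to $W$ of a very ample divisor $A_B$ of $B$ and of a point of $\p^1$. The divisor $K_W+h$ has positive degree on $C$, so it has a non-zero section there. Hence $K_W+h+k_0A\sim D$ for some integer $k_0\ge0$ and some effective divisor $D$.

Let $k>k_0$, and let $S\subset W$ be the pull-back of a general member of the very ample system $|kA_B\boxtimes\mathcal O(1)|$. This member is birationally the graph of some $t\in K$. As $\dim W\ge2$, Bertini's theorem shows that $S$ is smooth and irreducible, so $f^{-1}(t)=\operatorname{Spec}\C(S)$. Also $S\not\subset D$, and
\[
K_S\sim D|_S+(k-k_0)A|_S .
\]
Let $\Lambda$ be a general member of a family of curves of geometric genus $g$ covering $S$. The normal sheaf of its normalisation is generically generated by global sections, so $K_S\cdot\Lambda\le2g-2$. The curve $\Lambda$ is neither contained in $D$ nor contracted by the generically finite map $S\to B$. Therefore $2g-2\ge k-k_0$.
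\end{proof}

\begin{proposition}\label{DP}
Let $X\to B$ be a del Pezzo fibration of degree $d\ge3$ with a multisection of degree less than $d$, where $X$ is smooth and $\dim B\ge1$. Then the covering genus of $\Bir(X)$ is unbounded.
\end{proposition}
\begin{proof}
By Lemma~\ref{Invariance}, we may assume that the generic fibre is the surface $F$ of Lemma~\ref{Pencil}. Lemma~\ref{LargeGenus} gives fibres of $f$ which are closed points with residue fields $\C(S)$ of arbitrarily large covering genus. All but finitely many of them are in general position. For each of these, Lemma~\ref{SelfMap} gives an element of $\Bir(F)=\Bir(X/B)$ that contracts a hypersurface birational to $\p^1\times S$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{Main}}]
By Lemma~\ref{Invariance}, parts \eqref{M1} and \eqref{M2} follow from Propositions~\ref{Conic} and~\ref{DP}. Parts \eqref{M3} and \eqref{M4} follow from Theorem~\ref{Uniform}.
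\end{proof}

For the two examples below, let $B$ be a smooth non-uniruled variety of dimension $n-2\ge2$, and put $K=\C(B)$. Let $s,t$ be part of a system of local parameters at a point $b\in B$. There is a valuation $K^*\to\mathbb Z^2$ which sends $s,t$ to the standard basis and vanishes on the units at $b$. We define $X\to B$ by giving its generic fibre $F$. Since $B$ is not uniruled, $X\to B$ factors through every rational fibration of $X$ with rationally connected fibres. So $X$ is birational to a conic bundle or to a del Pezzo fibration only if $F$ is birational over $K$ to a conic bundle or to the corresponding del Pezzo surface.

\begin{example}\label{ExCubic}
Let $F$ be the cubic surface $x_0^3+sx_1^3+s^2x_2^3+tx_3^3=0$. The valuations of the coefficients $a_i$ are distinct modulo $3$. So $F$ has no rational point, and hence no point of degree $2$. None of the ratios $a_ia_j/a_ka_l$ with distinct indices is a cube, so $F$ has Picard rank $1$ by Segre's criterion \cite[\S21]{Man}. By Theorem~\ref{Isk}, $F$ is the only minimal surface in its birational class, so any other del Pezzo surface in this class has degree at most $2$. Thus $X$ is a cubic surface fibration and the covering genus of $\Bir(X)$ is bounded.
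\end{example}

\begin{example}\label{ExQuartic}
Let $u\in K$ be a non-square which is a unit at $b$. Put $(a_0,\dots,a_4)=(1,1,s,t,stu)$, and let $F\subset\p^4$ be the quartic del Pezzo surface
\[
\sum_{i=0}^4a_ix_i^2=\sum_{i=0}^4i\,a_ix_i^2=0 .
\]
The valuations of $a_1,\dots,a_4$ are distinct modulo $2$, so $F(K)=\varnothing$. The point $[1:\sqrt{-2}:1/\sqrt s:0:0]$ has degree $2$, so the covering genus of $\Bir(X)$ is unbounded.

Up to squares, the five quadrics of rank $4$ containing $F$ have discriminants $u,u,su,tu,st$. These are non-squares, so the Galois group exchanges the two conic classes $c_i,c_i'$ cut out by the planes of each of these quadrics. The differences $c_i-c_i'$ form a basis of $K_F^\perp\otimes\Q$, so $F$ has Picard rank $1$. By Theorem~\ref{Isk}, $F$ is not birational to a conic bundle. A smooth cubic surface birational to $F$ would have a point over $K(\sqrt s)$, hence over $K$, and then so would $F$. Thus $X$ is birational neither to a conic bundle nor to a cubic surface fibration.
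\end{example}

\section{The degree of irrationality in dimension $4$}\label{SecFour}

\begin{proposition}\label{IrrUnbounded}
Let $X$ be a smooth variety of dimension $n\ge4$, birational to a fibration of one of the three kinds in Theorem~\textup{\ref{Four}}. Then $\irr$ is unbounded on $\Exc(X)$.
\end{proposition}
\begin{proof}
If a variety $E$ dominates a variety $\Gamma$ of positive dimension, then $\irr(E)\ge\covgon(\Gamma)$, as one sees by pulling back general lines of projective space. By Lemma~\ref{Specialise}, it is thus enough to find a degenerating family on the generic fibre $F$, defined over $K=\C(B)$. Lemma~\ref{Torus} does this for conics and for del Pezzo surfaces of degree at least $6$. A quintic del Pezzo surface is rational over $K$, so that case reduces to conic bundles.

Let $F\subset\p^4$ have degree $4$. By Lemma~\ref{Pencil}, it has a rational point or a point over a quadratic extension $L$. Accordingly, put $P=F\times F$ or $P=\mathrm R_{L/K}F_L$. This is a unirational form of $F^2$. Take a dominant morphism $\Omega\to P$, with $\Omega$ open in an affine space over $K$, whose image consists of pairs in general position.

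Let $p\in P(\bar K)$ be a pair of distinct points on a line $\ell\subset F_{\bar K}$. For some finite extension $K'$ of $K$, there is a $K'((s))$-point of $\Omega$ whose image in $P$ specialises to $p$. The field $K'((s))$ is the completion of $K(t)$ at a closed point $t_0$ with residue field $K'$. Approximating the coordinates, we get a $K(t)$-point of $\Omega$ with the same property. It gives a pair $p_1(t),p_2(t)$ in general position, and hence a Geiser involution $\Phi_t$ of $F_{K(t)}$.

For general $x\in F(\bar K)$, the point $\Phi_t(x)$ is the fourth point of $F$ in the plane $\langle x,p_1(t),p_2(t)\rangle$. This plane specialises to $\langle x,\ell\rangle$. As the projection of $F$ from $\ell$ is birational, $\langle x,\ell\rangle$ meets $F$ outside $\ell$ only at $x$, and transversally there. So $\Phi_t(x)$ specialises to a point of $\ell$, and $\Phi$ is a degenerating family.
\end{proof}

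For the converse, we first show that the remaining del Pezzo surfaces do not lose their smooth fibres.

\begin{lemma}\label{Persist}
Let $\mathcal O$ be the local ring of a curve on a normal complex surface. Let $\mathcal F,\mathcal F'$ be smooth families of del Pezzo surfaces over $\mathcal O$ whose generic fibres $F,F'$ have Picard rank $1$. Assume that $F$ has degree at most $3$, or that it has degree $4$ and no closed point of degree at most $3$. Then no birational map $\mathcal F\rat\mathcal F'$ over $\mathcal O$ contracts the special fibre $F_0$.
\end{lemma}
\begin{proof}
For smooth families of del Pezzo surfaces of degree at most $4$, every isomorphism of the generic fibres extends to an isomorphism of the families \cite{Par}. By Theorem~\ref{Isk}, it remains to show that the following involutions of $F$ preserve the valuation defined by $F_0$.

\emph{Involutions centred at a rational point, in degree $2$ or $3$.} The point extends to a section, whose blow-up $\mathcal Y$ is smooth over $\mathcal O$. Since $|-K_{F_0}|$ defines a finite morphism, the blow-up of $F_0$ at any point has nef and big anticanonical divisor. By Kawamata--Viehweg vanishing, the relative anticanonical model of $\mathcal Y$ is a family of del Pezzo surfaces of degree $1$ or $2$ with Du Val singularities. It is therefore a hypersurface $w^2=f$ in $\p(1,1,2,3)$ or $\p(1,1,1,2)$ over $\mathcal O$. The involution is $w\mapsto-w$. It preserves the special fibre, which is irreducible and birational to $F_0$.

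\emph{Bertini involutions of a cubic surface.} Embed $\mathcal F$ in $\p^3_{\mathcal O}$. Let $\Lambda\subset\p^3_{\mathcal O}$ be the line spanned by the centre, and let $o$ be the section given by the third point of $\Lambda\cap F$. On a general plane section through $\Lambda$, the involution is the inversion for the group law with origin $o$.

Let $k$ be the residue field of $\mathcal O$, let $u$ be a parameter of the pencil of planes through $\Lambda$, and let $\mathcal O'$ be the localisation of $\mathcal O[u]$ with residue field $k(u)$. The generic plane section is a plane cubic $\mathcal C$ over the discrete valuation ring $\mathcal O'$. It has the same function field as $F$, and $F_0$ corresponds to a component of its special fibre $\mathcal C_0$. If the special line $\Lambda_0$ does not lie in $F_0$, then $\mathcal C_0$ is smooth and the inversion extends to $\mathcal C$.

If $\Lambda_0\subset F_0$, then $\mathcal C_0=\Lambda_0+Q$, where $Q$ is a smooth conic, and $F_0$ corresponds to $Q$. The residual conics cut out a base-point free pencil of degree $2$ on $\Lambda_0$, because $F_0$ is smooth. So $\Lambda_0\cap Q$ consists of two nodes which are conjugate over $k(u)$, and $\mathcal C$ has singularities of the same type $A_{m-1}$ at both, for some $m\ge1$. The geometric special fibre of the minimal regular model is then a cycle of $2m$ curves in which $\Lambda_0$ and $Q$ are opposite. The section $o$ specialises to a $k$-point of $\Lambda_0$, which is not a node, so $\Lambda_0$ is the identity component. The inversion acts by $-1$ on the component group $\mathbb Z/2m$, and so it preserves $Q$.
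\end{proof}

Next we bound the discriminant curves.

\begin{lemma}\label{Discriminant}
There is an integer $c\ge1$ with the following property. Let $X'/B'$ be one of the two Mori fibre spaces of a four-dimensional link with base $Z$, where $\dim B'=2$ and $\dim Z\le1$. Let $\Gamma\subset B'$ be a curve with $\gon(\Gamma)>c\cdot\irr(Z)$. Then $\Gamma$ dominates $Z$, and $X'/B'$ is smooth over the generic point of $\Gamma$.
\end{lemma}
\begin{proof}
If $Z$ is a curve, the general fibre of $B'\to Z$ is dominated by a rationally connected variety. So it is a rational curve, and so is every curve in a fibre. Hence $\Gamma$ dominates $Z$.

Let $z\in Z$ be general, let $V\to B'_z$ be the fibre of $X'\to B'$ over $z$, and put $m=\dim V$. Below, ``bounded'' means bounded independently of the link. Take a general member of $|-NK_{T_z}|$ with coefficient $1/N$, where $T$ is the central model. Its push-forward $\Delta$ under the birational contraction $T_z\rat V$ is big, $K_V+\Delta\sim_\Q0$, and $(V,\Delta)$ is $\frac12$-lc since the contraction is crepant for these pairs. By Theorem~\ref{BAB}, $V$ lies in a bounded family. Let $H$ be the corresponding very ample divisor. The numbers $H^m$ and $-K_V\cdot H^{m-1}$ are bounded.

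We claim that a general fibre $F$ of $V\to B'_z$ has bounded degree. On a common resolution of $T_z$ and $V$, let $L$ be the pull-back of $-NK_{T_z}$. It is nef, $L^m\ge1$, and $L\cdot H^{m-1}=-NK_V\cdot H^{m-1}$ is bounded. The Khovanskii--Teissier inequalities \cite[\S1.6]{Laz} give $L^{m-1}\cdot H\le(L\cdot H^{m-1})^{m-1}$. By Siu's criterion \cite[Theorem~2.2.15]{Laz}, $aL-H$ is big as soon as $aL^m>mL^{m-1}\cdot H$, hence for a bounded integer $a$. On the strict transform $\tilde F$ of $F$, the nef divisor $L$ pushes forward to $-NK_F$. Therefore
\[
H^2\cdot F\le a^2L^2\cdot\tilde F\le a^2(-NK_F)^2\le a^2\delta ,
\]
as claimed. So the Hilbert polynomial of $F$ lies in a finite set. The corresponding Hilbert schemes of the varieties $V$, together with their closed subsets $\Sigma$ of non-smooth members, form a bounded family.

As $B'_z$ is normal, $V\to B'_z$ is flat in codimension one on the base. Its flat locus maps injectively to the Hilbert scheme. The surface $F$ is smooth with trivial normal bundle, so the tangent space of the Hilbert scheme at $[F]$ has dimension $\dim B'_z$. The closure of the image is thus an irreducible component $\mathcal H$, and $\mathcal H\not\subset\Sigma$. By B\'ezout's theorem, the components of $\mathcal H\cap\Sigma$ of codimension one in $\mathcal H$ are bounded in number and in degree.

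Suppose that $X'/B'$ is not smooth over the generic point of $\Gamma$. Then the components of $\Gamma_z$ map birationally onto distinct such components. If $Z$ is a point, this bounds the degree of a birational model of $\Gamma$. If $Z$ is a curve, it bounds the degree of $\Gamma\to Z$. In both cases $\gon(\Gamma)\le c\cdot\irr(Z)$ for an absolute constant $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{Four}}]
One direction is Proposition~\ref{IrrUnbounded}. Assume that $X$ is birational to none of the listed fibrations. By Lemmas~\ref{Psef} and~\ref{Invariance}, we may replace $X$ with a Mori fibre space $X/B$. Every Mori fibre space birational to $X$ has a base of dimension at most $2$, and when the base is a surface, the generic fibre is as in Lemma~\ref{Persist}.

Let $R$ be the MRC quotient of $X$. By \cite{GHS}, it is also the MRC quotient of the base $Z$ of any link between such Mori fibre spaces. As $\dim Z\le2$, the variety $Z$ is birational to the product of $R$ with a projective space, so $\irr(Z)\le\irr(R)$. Take $U\subset B$ as in Section~\ref{SecBound}; if $\dim B=2$, shrink it so that $X/B$ is smooth over $U$. Choose $g\ge c\cdot\irr(R)$ such that every curve in $B\setminus U$ has gonality at most $g$.

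Let $E\subset X$ be a hypersurface, not lying over $B\setminus U$, with $\irr(E)>\delta g$. It suffices to show that no $\varphi\in\Bir(X)$ contracts $E$. Decompose $\varphi$ into links
\[
X/B=X_0/B_0\rat\cdots\rat X_k/B_k=X/B .
\]
Call an index $i$ \emph{good} if the image of $E$ in $X_i$ is a hypersurface, and one of the following holds:
\begin{itemize}
\item it dominates $B_i$;
\item $B_i$ is a surface, $E$ maps onto a curve $\Gamma\subset B_i$ with $\gon(\Gamma)>g$, and $X_i/B_i$ is smooth over the generic point of $\Gamma$.
\end{itemize}
The index $0$ is good by Lemma~\ref{Degree}\eqref{D1}. We show that for each good $i<k$ there is a larger good index. Then $k$ is good, which ends the proof. Let $Z$ be the base of the link $X_i\rat X_{i+1}$.

Suppose that $E$ dominates $Z$. By Lemmas~\ref{Contracted} and~\ref{Degree}\eqref{D1}, the link does not contract $E$. If $E$ dominates $B_{i+1}$, then $i+1$ is good. Otherwise, Lemmas~\ref{Vertical} and~\ref{Degree}\eqref{D1} show that its image $\Gamma\subset B_{i+1}$ is a hypersurface with $\irr(\Gamma)>g$. So $B_{i+1}$ is a surface, and $\dim Z\le1$ since $\Gamma$ dominates $Z$. By Lemma~\ref{Discriminant}, $i+1$ is good.

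Suppose that $E$ does not dominate $Z$. Then $E$ lies over a curve $\Gamma\subset B_i$ as in the second condition, and Lemma~\ref{Discriminant} forces $\dim Z=2$. Let $j>i$ be maximal such that all links between $X_i$ and $X_j$ have a base of dimension $2$. The map $X_i\rat X_j$ covers a birational map $B_i\rat B_j$. Since $B_j$ has rational singularities and $\Gamma$ is not rational, $\Gamma$ is also a curve on $B_j$. The fibration $X_j/B_j$ is smooth over its generic point. Indeed, for $j=k$ this follows from the choice of $g$, and for $j<k$ it follows from Lemma~\ref{Discriminant} applied to the next link. By Lemma~\ref{Persist}, the map $X_i\rat X_j$ does not contract $E$, so $j$ is good.
\end{proof}

\end{document}
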